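# Modular characters are PSPACE-complete, and torsion grows superexponentially

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large fixed prime $p$, computing weight multiplicities of irreducible $GL_n$-modules in characteristic $p$ is PSPACE-complete. So is computing decomposition numbers of symmetric groups. Hence these numbers have no signed combinatorial formula unless $\mathsf{PSPACE}=\mathsf P^{\#\mathsf P}$. We also prove that Lusztig's character formula for $SL_N$ fails for every prime $N<p\le N^{cN}$, where $c>0$ is absolute and $N$ is large. Both results come from a construction that realizes computations inside singularities of Schubert varieties.

## 1. Introduction

Let $L(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ be the simple, induced and indecomposable tilting modules of $GL_n$ in characteristic $p$. Let $S^\lambda$ and $D^\mu$ be the Specht and simple modules of a symmetric group.

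Fiebig [F1] expresses $\dim L(\lambda)_\mu$ as the rank modulo $p$ of an explicit, exponentially large integer matrix. He deduces that this number is $p$-periodic in $\lambda$, for fixed $\lambda-\mu$, when all simple-root coefficients of $\lambda-\mu$ are less than $p$. Two central questions lie behind this work. Can such ranks be replaced by a combinatorial formula? And how large must $p$ be for Lusztig's formula to hold?

### Previous results

Let ${}^ph_{x,w}$ denote the $p$-Kazhdan–Lusztig polynomials, which record the stalks of parity sheaves [JMW]. Call $p$ a *torsion prime for $S_N$* if some ${}^ph_{x,w}$ with $x,w\in S_N$ differs from the ordinary Kazhdan–Lusztig polynomial. If $p>N$ is a torsion prime for $S_N$, then Lusztig's formula fails for $SL_N$ in characteristic $p$ ([So], [W1, §7]).

- Lusztig's formula holds for $p\gg0$ [AJS]. Fiebig [F2] gave an explicit bound, doubly exponential in a power of $N$.
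- Polo showed that $p$ is a torsion prime for $S_{4p}$. Williamson, with Kontorovich and McNamara [W1], showed that the largest torsion prime grows at least exponentially in $N$. To my knowledge this is still the best lower bound; see [BT] for a recent account.
- Riche and Williamson [RW] expressed tilting characters, for all $p$, through $p$-Kazhdan–Lusztig polynomials. These are again computed from ranks modulo $p$.
- In characteristic zero, weight multiplicities count tableaux, and characters of symmetric groups are signed counts. Their complexity is studied in [Na, IPP]. I know of no earlier hardness result for the modular problems at a fixed prime.

### New results

Partitions are written in unary, and the rank is not fixed. A function is *PSPACE-hard* if every language in PSPACE can be decided in polynomial time with that function as an oracle. It is *PSPACE-complete* if it is also computable in polynomial space.

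**Theorem A.** *There is an absolute constant $c_0$ such that, for each fixed prime $p>4c_0$, the following functions of $(\lambda,\mu)$ are PSPACE-complete:*

1. *the weight multiplicity $\dim L(\lambda)_\mu$, even when every simple-root coefficient of $\lambda-\mu$ is at most $c_0$;*
2. *each of $[S^\lambda:D^\mu]$, $[\nabla(\lambda):L(\mu)]$ and $(T(\mu):\nabla(\lambda))$.*

*For every fixed prime $p$, computing ${}^ph_{x,w}(1)$ for symmetric groups is PSPACE-hard.*

Thus the full difficulty already occurs within the range of Fiebig's $p$-periodicity.

The standard formalization of a signed combinatorial formula is the class GapP. It consists of signed counts of objects of polynomial size that can be recognized in polynomial time. It is closed under exponentially long sums and polynomially long products. Every GapP function can be computed with a $\#\mathsf P$ oracle, so we obtain:

**Corollary B.** *None of the functions in Theorem A lies in GapP unless $\mathsf{PSPACE}=\mathsf P^{\#\mathsf P}$.*

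For a positive rational $\tau$, let $\kappa(\tau)$ be the least number of operations $(a,b)\mapsto a+b$ and $a\mapsto1/a$ needed to obtain $\tau$ from $1$. Intermediate results may be reused.

**Theorem C.** *There are absolute constants $C,c>0$ with the following properties.*

1. *Every odd prime dividing the numerator of $\tau$ is a torsion prime for $S_N$ whenever $N\ge C\kappa(\tau)$.*
2. *For large $N$, every prime $p\le N^{cN}$ is a torsion prime for $S_N$.*
3. *For $k\ge2$, every prime factor of $2^k\pm1$ is a torsion prime for $S_N$ whenever $N\ge C\log k$.*

Part (2) is unconditional. Part (3) shows that, if there are infinitely many Mersenne primes, then Lusztig's formula fails at a prime $p\ge\exp\exp(c'N)$ for infinitely many $N$, with $c'>0$. Under that hypothesis, the doubly exponential shape of Fiebig's bound is necessary.

I have not optimized $c_0$. Parts (1) and (2) of Theorem A are not proved here for small primes.

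### Method

We attach a product of linear forms to a graph and realize it as the Euler class in a resolution of a Schubert slice. Computing intersection forms by Euler classes goes back to Braden, Polo, Williamson [W2] and McNamara [Mc]. The four-cycle gives the Kashiwara–Saito singularity. The simulation of machines by binomial ideals follows the idea of Mayr and Meyer [MM], and the interpolation in §6 is in the style of Valiant's counting reductions.

## 2. Networks

A *network* is a finite loopless multigraph $G=(\mathcal V,E)$ with an integer $d_v\ge2$ at each vertex. We regard the vertices as variables of degree one. Over a commutative ring $R$, put
$$A_G=R[\mathcal V]/(v^{d_v}:v\in\mathcal V),\qquad e_G=\prod_{vv'\in E}(v+v'),\qquad M_G=e_GA_G .$$
Let $r_p(G)$ and $r_0(G)$ be the dimensions of $M_G$ over $\mathbb F_p$ and $\mathbb Q$.

Write $\int\phi$ for the coefficient of $\prod v^{d_v-1}$ in $e_G\phi$. Then $M_G\cong A_G/\operatorname{Ann}(e_G)$ is a graded algebra, in which $\phi=0$ exactly when $\int\phi\psi=0$ for all $\psi$. If it is nonzero, its top degree is
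$$\delta=\sum_v(d_v-1)-|E|.$$

A vertex with $d_v=2$ is a *wire*, and one with $d_v=3$ is a *hub*. A network is *simple* if it consists of wires and hubs, and its hubs are pairwise nonadjacent and have degree at least three.

A network has *width at most $w$* if its vertices are linearly ordered so that at most $w$ edges cross each gap. Our algorithms produce these orderings.

Adding vertices and edges replaces $M=M_G$ by $e'(M\otimes A')$. Here $A'$ is the truncated polynomial ring in the new vertices, and $e'$ is the product over the new edges. This operation is additive in $M$. Polynomial relations that hold on $M$ continue to hold afterwards.

**Lemma 2.1.**

1. *Suppose $a^2=0$ on $M$. Joining a new wire $z$ to $a$ leaves $M$ unchanged, with $z$ acting as $a$.*
2. *Suppose $ab=(a+b)^2=0$ on $M$. Joining a new hub $z$ to $a$ and $b$ leaves $M$ unchanged, with $z$ acting as $a+b$.*

*Proof.* Put $s=a$ or $s=a+b$, respectively. The new factor is $g=z+s$ or $g=z(z+s)$. It is monic of degree $d_z-1$ in $z$, and $(z-s)g=0$. Hence multiplication by $g$ maps $M$ isomorphically onto the new module. ∎

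We call the wire in (1) a *copy* of $a$. A *sum gate* is a hub joined to two input wires and one new output wire; it is operation (2) followed by (1). By (1), an edge with a wire as an endpoint may be subdivided by wires without changing the module.

The *multiplier* $P_k$ on a wire $a=a_0$ is defined as follows. Let $b_1$ be a copy of $a_0$. For $1\le j<k$, let $a_j$ be a copy of $a_{j-1}$, and let $b_{j+1}$ be the output of a sum gate on $a_j,b_j$. The module is unchanged, and the output $b_k$ acts as $ka$. The width of $P_k$ is bounded independently of $k$.

## 3. Networks as Schubert singularities

Fix the content of a word $\theta\in\{1,\dots,m\}^N$. Such words index the coordinate flags
$$W^\theta_j=\langle\epsilon_i:\theta_i\le j\rangle$$
in a partial flag variety $Fl$ of $\mathbb C^N$. Let $C_\theta$ be the orbit of $W^\theta$ under the upper triangular group $B$. Let $\mathcal E_\theta$ be the indecomposable parity sheaf on $\overline{C_\theta}$, with coefficients in characteristic $p\ge0$.

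Write $h_p(\theta,\theta')$ for the total dimension of the stalk of $\mathcal E_{\theta'}$ at $W^\theta$. This equals ${}^ph_{x,w}(1)$ for the corresponding maximal coset representatives. Write $h_p^{-1}$ for the inverse of this unitriangular matrix.

We use the following standard result ([JMW, §§2–3]; for the Euler class, see [Mc, Proposition 3.1]).

**Fact 3.1.** *Let $O\subset Fl$ be open and $B$-stable. Let $f:\widetilde X\to O$ be a proper $B$-equivariant map from a smooth variety, whose nonempty fibres are products of projective spaces. The direct image of the constant sheaf is a sum of shifts of the $\mathcal E_\theta|_O$. The total multiplicity of $\mathcal E_\theta$ is the rank of multiplication, on the cohomology of a fibre over $C_\theta$, by the Euler class of the normal bundle of $f^{-1}(C_\theta)$.*

A network without isolated vertices is *drawable* if its vertices are divided into *sources*, *middle vertices* and *sinks* as follows. Each middle vertex is a wire with exactly two edges, one to a source and one to a sink, and there are no other edges. Subdividing each edge of a simple network without isolated vertices into four makes it drawable: old vertices become sources and midpoints become sinks.

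For $T\subset E$, call the endpoints of the edges in $T$ *frozen*, and put
$$e_T=\prod_{vv'\notin T}(v+v')\ \in\ A_G/(\text{frozen vertices}).$$
Call $G$ *$p$-rigid* if $e_T=0$ over $\mathbb F_p$ whenever $\emptyset\ne T\ne E$.

**Theorem 3.2.** *From a drawable network $G$ one can compute, in polynomial time, words $\eta,\zeta\in\{1,\dots,m\}^N$ of equal content, where $N=\sum d_v$. The number $m$ and all partial sums of $\zeta-\eta$ are bounded in terms of the width and $\max d_v$. For every prime $p$:*

1. *If $G$ is $p$-rigid, then $h_p(\eta,\zeta)=\prod_vd_v-r_p(G)$.*
2. *With ranks of multiplication operators taken on $A_G$ over $\mathbb F_p$,*
$$h_p^{-1}(\eta,\zeta)=\sum_{S\subset\mathcal V,\ T\subset E}(-1)^{|S|+|E\setminus T|}\operatorname{rk}\Big(\prod_{v\in S}v\prod_{vv'\in T}(v+v')\Big).$$
3. *If $r_p(G)\ne r_0(G)$, then $p$ is a torsion prime for $S_N$.*

*Proof.* **Step 1: a drawing.** We place each vertex $v$ at an integer point $(i(v),\eta(v))$.

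List the sinks in the given order as $u_1,u_2,\dots$. To a source $x$ attach the smallest interval containing all $j$ for which there is a path $x-y-u_j$. Colour the sources greedily with colours $b(x)\in\{0,\dots,K-1\}$, so that intersecting intervals have different colours. Let $\Delta$ be the maximal degree.

For width $w$ we have $\Delta\le2w$ and can take $K\le3w$. Indeed, a source whose interval contains $j$ either has a path of length two to $u_j$, or lies on a path between two of its sinks that crosses the gap after $u_j$.

Give a source height $\eta(x)=(\Delta+1)b(x)+1$. Give its $k$ neighbours the heights $\eta(x)+k,\dots,\eta(x)+1$, in the order of their sinks. Give all sinks height $m=(\Delta+1)K+1$.

From left to right, arrange the vertices in groups. Group $j$ consists of the sources whose intervals start at $j$, then the neighbours of $u_j$ in decreasing height, and then $u_j$.

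Write $c\prec c'$ if the point $c'$ is strictly northeast of $c$. Direct edges northeast, and associate to each edge the open rectangle having it as diagonal. A *test point* is a point of $(\mathbb Z+\frac12)^2$. It is *free* if it lies in no rectangle. The neighbours of any source or sink descend from left to right, and this gives:

- **(D1)** For a middle vertex $y$, the points $y\pm(\frac12,-\frac12)$ are free. The point $y-(\frac12,\frac12)$ lies only in the rectangle of its incoming edge, and $y+(\frac12,\frac12)$ only in that of its outgoing edge.
- **(D2)** For a source $x$, the point $x+(\frac12,\frac12)$ lies in exactly the rectangles of the edges at $x$. The same holds for a sink $u$ and the point $u-(\frac12,\frac12)$.

We also have:

- **(D3)** If $v\prec v'$ are not adjacent, there is a free $c$ with $v\prec c\prec v'$.

If $v$ is a middle vertex with sink $u$, take $c=(i(u)+\frac12,\eta(v)+\frac12)$. If $v$ is a source and $\eta(v')>\eta(v)+\Delta$, take $c=v+(\frac12,\Delta+\frac12)$. In the remaining case $v'$ is a neighbour of a later source $x'$ of the same colour as $v$, and we take $c=x'+(-\frac12,\frac12)$.

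**Step 2: the slice.** Write $\mathbb C^N=\bigoplus V_v$, with blocks of dimension $d_v$ ordered from left to right. Let $F_i$ be the sum of the first $i$ blocks. Let $\eta$ be the word that repeats each height $\eta(v)$ exactly $d_v$ times.

The opposite Schubert cell $\Omega$ through $W^\eta$ is the affine space of block matrices
$$Z=(Z_{vv'}:V_v\to V_{v'})_{v\prec v'},$$
where $Z$ represents the flag $W=(1+Z)W^\eta$.

For $c=(i+\frac12,j+\frac12)$, define
$$\Sigma_c:\bigoplus_{v\prec c}V_v\longrightarrow\bigoplus_{c\prec v'}V_{v'}$$
to have blocks $\sum(-1)^kZ_{v_kv'}\cdots Z_{vv_1}$. The sum runs over chains $v\prec v_1\prec\dots\prec v_k\prec v'$, with $k\ge0$ and all intermediate vertices southeast of $c$. This is the Schur complement of the southeast block in the map $W_j\to\mathbb C^N/F_i$. Thus Gaussian elimination gives identifications, algebraic in $Z$,
$$W_j\cap F_i\cong\ker\Sigma_c,\qquad \mathbb C^N/(W_j+F_i)\cong\operatorname{coker}\Sigma_c. \tag{3.1}$$
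In particular, $\operatorname{rk}\Sigma_c$ depends only on the Schubert cell of $W$.

Let $\mathbb P_v$ parametrize hyperplanes $H_v\subset V_v$ if $v$ is a source, and lines $H_v\subset V_v$ otherwise. Identify $H^*(\prod\mathbb P_v)$ with $A_G$ using the hyperplane classes. An edge $e:v\to v'$ gives a line bundle
$$\mathcal L_e=\operatorname{Hom}(V_v/H_v,H_{v'}),\qquad c_1(\mathcal L_e)=-(v+v').$$
Let $Y$ be the total space of $\bigoplus\mathcal L_e$. Forgetting the $H_v$ defines a proper map $\pi:Y\to\Omega$, whose image $X$ is irreducible.

We claim that $X$ is cut out by the conditions
$$\Sigma_c=0\text{ at free points},\qquad \operatorname{rk}\Sigma_c\le1\text{ at the points in (D2)}.$$
On $X$ all products of two blocks vanish. So $\Sigma_c$ is the sum of the $Z_e$ whose rectangles contain $c$, and the conditions hold.

Conversely, assume the conditions. We show that $Z_{vv'}=0$ for non-edges by induction on $i(v')-i(v)$. By the induction hypothesis, only $Z_{vv'}$ and paths of two edges contribute to the $(v,v')$ block of $\Sigma_c$. If there is no such path, use (D3). Otherwise let $y_1,\dots,y_k$ be the middle vertices of these paths, from left to right. The free point $y_k+(\frac12,-\frac12)$ gives $Z_{vv'}=0$. The free points $y_l+(-\frac12,\frac12)$ then give
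$$\sum_{l'\ge l}Z_{y_{l'}v'}Z_{vy_{l'}}=0\qquad(1\le l\le k),$$
so each product vanishes. These equations provide $H_v$ at middle vertices, and the rank conditions provide it at sources and sinks. This proves the claim.

It follows that $X=\Omega\cap\overline{C_\zeta}$ for some word $\zeta$.

**Step 3: the strata.** Let $X_T\subset X$ be the locus where $T$ is the set of edges with $Z_e\ne0$. By (D1), it is a union of intersections $C_\theta\cap\Omega$. A nonzero $Z_e$ determines $H_v$ at both ends of $e$. Hence $X_T$ is smooth and irreducible, and
$$\pi^{-1}(X_T)=X_T\times\prod_{v\text{ not frozen}}\mathbb P_v .$$
The normal bundle of this subvariety of $Y$ is $\bigoplus_{e\notin T}\mathcal L_e$.

The rectangles containing a test point belong to edges at one source and edges at one sink. These two families use different rows and columns of $\Sigma_c$. Thus $\operatorname{rk}\Sigma_c\le2$, and this rank is constant on $X_E$. At the end of block $i$, the partial sum of $\zeta-\eta$ is $\sum_j\operatorname{rk}\Sigma_{(i+1/2,\,j+1/2)}\le2m$. This gives the asserted bound on partial sums.

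The constancy of the ranks also shows that $X_E$ lies in one orbit of the stabilizer of $F_\bullet$. The Schubert cells in that orbit are distinguished by the positions of the flags that $W$ induces on the $V_v$.

The flag induced on $V_v$ is $0\subset H_v\subset V_v$. Indeed, these are the only subspaces invariant under the stabilizer of $Z$ in $GL(V_v)$. By (3.1), $H_v$ does occur: it is induced by $W_{\eta(v)}$ if $v$ is not a sink, and by $W_{m-1}$ if $v$ is a sink.

Consequently $\pi$ identifies $C_\zeta\cap\Omega$ with the complement in $Y$ of the following transverse divisors:
$$\{Z_e=0\}\quad(e\in E),\qquad \{H_v\text{ lies in the Schubert hyperplane of }\mathbb P_v\}\quad(v\in\mathcal V). \tag{3.2}$$
This complement contains an explicit matrix with entries $0,1$. Gaussian elimination on that matrix computes $\zeta$.

**Step 4: equivariance.** On $C_\zeta$, consider the map to a product of Grassmannians recording

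- $W_j\cap F_i$ at the test point $v+(\frac12,\frac12)$, for every non-sink $v$;
- $W_j+F_i$ at the test point $u-(\frac12,\frac12)$, for every sink $u$.

Let $\widetilde X$ be the closure of its graph over the open set $O=B\Omega$. It is a $B$-variety, proper over $O$.

There is a subgroup $U\subset B$ such that $U\times\Omega\to Fl$ is an open embedding. By (3.1), the recorded subspaces on $C_\zeta\cap\Omega$ amount to the $H_v$. Thus $\widetilde X$ restricts to $U\times Y$ over $U\Omega$. Translating by $B$ shows that $\widetilde X$ is smooth, so Fact 3.1 applies.

**Step 5: multiplicities.** Let $C_{\zeta_T}$ be the cell containing the generic point of $X_T$. The multiplicity of $\mathcal E_{\zeta_T}$ is $\operatorname{rk}e_T$. Any other cell meeting $X_T$ does so in positive codimension. Its normal bundle then has a trivial subbundle on the fibre, so its multiplicity is zero. Taking stalks at $Z=0$ gives, in every characteristic,
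$$\prod_vd_v=\sum_{T\subset E}\operatorname{rk}(e_T)\,h_p(\eta,\zeta_T). \tag{3.3}$$

The terms $T=\emptyset$ and $T=E$ are $r_p(G)$ and $h_p(\eta,\zeta)$. This proves (1).

If $p$ is not a torsion prime, then $h_p=h_0$. Ranks can only drop modulo $p$, so comparing the two versions of (3.3) gives $r_p(G)=r_0(G)$. This proves (3).

Finally, the divisors (3.2) extend to the components of the complement of the open $B$-orbit in $\widetilde X$. These components are $B$-stable. Apply Fact 3.1 to the intersection of those indexed by $S$ and $E\setminus T$. The multiplicity of $\mathcal E_\eta$ is the rank appearing in (2). It also equals
$$\sum_\theta h_p^{-1}(\eta,\theta)\,\chi(\text{fibre over }W^\theta).$$
By inclusion–exclusion, the alternating sum of these Euler characteristics is $1$ for $\theta=\zeta$ and $0$ otherwise. This proves (2). ∎

## 4. Networks simulate polynomial space

In this section we work over $\mathbb F_p$, for any fixed prime $p$. All bounds on width are independent of $p$.

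The basic operation replaces a product $ab$ by a product of two new variables that are annihilated by everything annihilating $ab$.

**Lemma 4.1 (refactoring).** *To wires $a,b$ of a network with module $M$ one can attach a simple network of bounded width, containing wires $g,g'$, so that the new module $M'$ satisfies:*

1. *$gg'=ab$ on $M'$.*
2. *If $\phi$ is a polynomial in the old variables and $\phi abM=0$, then $\phi g=\phi g'=0$ on $M'$.*
3. *Over the old variables, $M'$ is the direct sum of $M$ and some copies of $abM$.*

*Proof.* Start with a separate hub joined to four wires $x_1,\dots,x_4$. Then $\delta=2$, and $\int x_ix_j=1$ for $i\ne j$.

Consider attaching a copy or a sum gate, with output $z$ and sum of inputs $s$. Even when the hypothesis of Lemma 2.1 fails, $\delta$ is unchanged. Extracting coefficients shows that, for $\phi$ in the earlier variables, $\int\phi$ is unchanged and $\int z\phi=\int s\phi$.

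Using such gates and the multiplier $P_{p-1}$, construct first $g$ and then $g'$ by circuits for the linear forms
$$\ell=x_3-x_1-x_2,\qquad \ell'=x_1+x_2-x_4 .$$
Both forms pair to zero with $x_1$ and $x_2$, and $\int\ell\ell'=1$. In the resulting algebra $Q$ we therefore have
$$gg'=x_1x_2\ne0,\qquad gx_i=g'x_i=0\quad(i=1,2).$$
Over $\mathbb F_p[x_1,x_2]/(x_1^2,x_2^2)$, the module $Q$ is the sum of the free module generated by $1$ and the orthogonal complement of $x_1,x_2$ in degree one. This complement is killed by $x_1$ and $x_2$.

Now join $a$ to $x_1$ and $b$ to $x_2$, so that $M'=(a+x_1)(b+x_2)(M\otimes Q)$. On $M'$ we have $x_1=a$ and $x_2=b$, giving (1). The identity $g(a+x_1)(b+x_2)=gab$, and its analogue for $g'$, give (2). The decomposition of $Q$ and Lemma 2.1 give (3). ∎

Fix a PSPACE-complete language $\mathcal L$.

**Proposition 4.2.** *From an input $\omega$ one can construct, in polynomial time, four simple networks of bounded width such that*
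$$r_p(G_1)+r_p(G_2)-r_p(G_3)-r_p(G_4)=\begin{cases}2&\text{if }\omega\in\mathcal L,\\0&\text{otherwise.}\end{cases}$$

*Proof.* **From a machine to ideals.** Use a deterministic machine with a fixed alphabet and state set, on $n=|\omega|^{O(1)}$ cells. Its head moves at every step, and we allow its rules to depend on the cell. From the start state at cell $1$, it first sweeps across the whole tape and overwrites it with the padded input. It then decides whether $\omega\in\mathcal L$. If so, it halts at cell $1$ in an accepting state.

Mark each tape letter as left of the head ($\mathsf L$), under the head ($\mathsf H$, together with the state), or right of the head ($\mathsf R$). The legal adjacent pairs have types $\mathsf{LL},\mathsf{LH},\mathsf{HR},\mathsf{RR}$.

Let $A$ be the polynomial ring on variables $x_{i,s}$, indexed by cells and marked letters, modulo their squares. Let $I$ be generated by

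- $x_{i,s}x_{i,s'}$ for $s\ne s'$;
- $x_{i,s}x_{i+1,s'}$ for illegal pairs $ss'$;
- $x_{i,s}x_{i+1,s'}-x_{i,t}x_{i+1,t'}$ for moves $ss'\to tt'$ at cells $i,i+1$.

Moves preserve legality in both directions. So $A/I$ has a basis consisting of the classes of legal, partially filled tapes under the equivalence relation generated by moves.

Let $J$ be generated by the monomials $x_{1,s}x_{2,s'}$ in which $s$ carries the start state. Define $J'$ in the same way using the accepting state. Then
$$\dim(I+J)+\dim(I+J')-\dim I-\dim(I+J+J') \tag{4.1}$$
counts the classes containing both a start tape and an accepting tape.

Moves preserve the set of filled cells and act independently on its maximal intervals. In a start tape, the interval containing cell $1$ has exactly one head. By determinism, it is equivalent to an accepting configuration only if its forward run reaches that configuration. If the interval is not the whole tape, the initial sweep gets stuck. All full start tapes are equivalent. Thus (4.1) is $1$ if $\omega\in\mathcal L$, and $0$ otherwise.

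It remains to construct, for each of these four ideals $\mathfrak a=(f_1,\dots,f_k)$, a network with $r_p=2\dim\mathfrak a$.

**From an ideal to one polynomial.** Start with the isolated wires $x_{i,s}$, whose module is $A$. Add wires $a,b$, and refactor $ab=y_jy_j'$ for $j=1,\dots,k$. The module is now $A\otimes Q$, where $Q$ has Poincaré duality with top degree two. Lemma 4.1 gives $y_iy_j'=\delta_{ij}ab$ and $ab\ne0$.

Put $f=\sum f_jy_j$. The map $f:A\otimes Q^0\to A\otimes Q^1$ has kernel $\operatorname{Ann}\mathfrak a$, so its rank is $\dim\mathfrak a$ by duality in $A$. The map $f:A\otimes Q^1\to A\otimes Q^2$ has image $\mathfrak a\otimes Q^2$. Hence
$$\dim f(A\otimes Q)=2\dim\mathfrak a .$$

**Multiplying by $f$.** Write $f=\sum_\nu\pm a_\nu b_\nu c_\nu$, where the factors are wires. Add a new isolated wire $t$. For each $\nu$ in turn, refactor three times:
$$ta_\nu=g_{\nu1}t_\nu,\qquad t_\nu b_\nu=g_{\nu2}t'_\nu,\qquad t'_\nu c_\nu=g_{\nu3}g_{\nu4}.$$
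Absorb the sign into $g_{\nu4}$ with a multiplier.

By Lemma 4.1(2), every earlier variable that annihilates $t$ annihilates all four $g_{\nu l}$. In particular $tg_{\nu l}=0$. It follows that $g_{\nu l}g_{\nu'l'}=0$ for $\nu\ne\nu'$. Sum gates therefore produce $s_l=\sum_\nu g_{\nu l}$ without changing the module, and
$$s_1s_2s_3s_4=tf .$$

Multiply the module by each $s_l$, by joining $s_l$ to the output of a multiplier $P_p$ on $s_l$, which acts as zero. All the extra summands created by these refactorings are killed by $t$. So the final module is isomorphic to $f(A\otimes Q)$.

**Width.** Divide the graph into $n$ stages. Stage $i$ contains the $x_{i,s}$ and all attachments belonging to generators whose last cell is $i$, including their gates in the four running sums. Put the final multiplications in stage $n$. Replace each of $a,b,t$ by a path of copies, one per stage.

Each stage has boundedly many attachments, each of bounded width. Only consecutive stages are joined, and by boundedly many edges. So the width is bounded. ∎

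## 5. Isolating the rank

Formula (3.3) and Theorem 3.2(2) both contain exponentially many unwanted terms. We remove them in two different ways.

**Lemma 5.1.** *Fix $p$. From a simple network $G$ one can construct, in polynomial time, a $p$-rigid drawable network $G'$ with $r_p(G')=r_p(G)$. All $d_v$ are at most four, and the width increases by at most an absolute constant.*

*Proof.* **Construction.** Attach a multiplier $P_p$ to every wire of $G$. Add their outputs with a chain of sum gates, with final output $o$. Subdivide every edge into four. This gives a drawable network $G^+$ with the same module as $G$. Call its sources and sinks *guarded*.

Join $o$ to a new wire $a$, and attach to $a$ another multiplier $P^*=P_p$. To the output of $P^*$ attach a path of copies $z_v$, one for each guarded vertex $v$. Join $z_v$ to $v$, and raise $d_v$ by one.

Subdivide each new edge into four, except that $z_vv$ is subdivided into two when $v$ is a sink. The result $G'$ is drawable. Call the part between $P^*$ and the guarded vertices the *tree*.

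Direct the edges of the multipliers, the sum chain, and the path from $o$ to $a$ from input to output. Direct the tree away from $P^*$. Place each multiplier next to its input, and run the sum chain and the tree alongside the given ordering. This increases the width by a constant.

**The module.** Multiply in the factors of $P^*$ and the tree first. By Lemma 2.1, all tree vertices act as zero. The edge entering a guarded vertex $v$ then contributes the factor $v$, which undoes the increase of $d_v$. What remains is $G^+$ with some copies of $o$. Thus $r_p(G')=r_p(G)$.

**Rigidity.** Suppose $T\ne\emptyset$ and $e_T\ne0$. Then $T$ contains every edge with two frozen ends. It suffices to show that all vertices are frozen.

Multiply in the factors of $e_T$ one at a time. Say that a relation *holds* once it annihilates the partial product. Frozen variables are zero. An unfrozen copy or gate acquires its usual value when its incoming factors are included, by Lemma 2.1.

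Call a directed edge *bad* if its head is frozen and its tail is not. Its factor is its tail variable. So an edge whose tail is already known to be zero cannot be bad.

Consider a subdivided multiplier $P_p$ with input $x$, whose vertices satisfy their original nilpotency relations. After including its factors, we have:

- **(i)** its output is zero;
- **(ii)** if any of its vertices is frozen, then $x=0$ holds;
- **(iii)** if its output is frozen, then all its vertices are frozen.

Indeed, every value in it is a scalar multiple of $x$. If some vertex is frozen, then either $x$ is frozen or a bad edge contributes a multiple of $x$. This proves (ii). If no vertex is frozen, the output is $px=0$, so (i) holds in both cases.

For (iii), suppose the output is frozen and $x$ is not. Every path from input to output contains a bad edge. Since $x^2=0$, there is only one bad edge. There are two edge-disjoint paths from $x$ to the last hub, so the bad edge lies after that hub. Its tail then has value $px=0$, a contradiction. Hence $x$ is frozen. All values are now zero, so there is no bad edge. Every vertex has a path to the output, which proves (iii).

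Include the factors of $P^*$ and then those of the tree. By (i), all tree values are zero, so the tree has no bad edge. Each unfrozen guarded vertex $v$ receives the factor $v$, so its original nilpotency relation holds.

Next include the other multipliers, the sum chain, and the path from $o$ to $a$. By (i), the chain and this path have no bad edge. If $a$ is unfrozen, the last edge contributes the factor $a$. By (ii), it follows that if any vertex of $P^*$ is frozen, then $a$ is frozen.

Some vertex of $P^*$ is frozen. To see this, take an edge of $T$ outside $P^*$. If it lies in $G^+$, it has a guarded endpoint. If it lies on the path from $o$ to $a$, the guarded vertex $o$ is frozen. Otherwise it has an endpoint in the tree. In each case the output of $P^*$ is frozen, because the tree has no bad edge.

Thus $a$ is frozen. Going backwards, the sum chain and all multiplier outputs feeding it are frozen. By (iii), these multipliers are entirely frozen. In particular, all wires of $G$ are frozen.

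Suppose the subdivided graph $G$ still has a component $S$ of unfrozen vertices. Then $S$ is a path inside one edge, or a subdivided star around one hub. In either case more than $\sum_{v\in S}(d_v-1)$ of its edges meet $S$, where $d_v$ has its original value. The product of their factors vanishes by degree, a contradiction.

So all of $G^+$ is frozen. Hence so is the tree, and by (iii) so is $P^*$. ∎

**Lemma 5.2.** *Let $p\ne3$. From a simple network $G$ one can construct, in polynomial time, a drawable network whose words in Theorem 3.2 satisfy*
$$h_p^{-1}(\eta,\zeta)\equiv r_p(G)\pmod 3 .$$
*Its width and all its $d_v$ are bounded in terms of the width of $G$.*

*Proof.* At each hub $u$ of degree $k$, triple all edges and set $d_u=2k+3$. Subdivide every edge into twelve. The old vertices are sources, and sinks and sources alternate at even distances along each path. Finally attach two pendant paths, each of two new wires, to each of these sources and sinks. The result is drawable.

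Use formal $\mathbb F_3$-linear combinations of symbols $[f]$, where $f$ is a polynomial and $[f][g]=[fg]$. Extend rank linearly, modulo $3$. By Theorem 3.2(2), we must evaluate the rank of
$$\prod_v(1-[v])\prod_{vv'\in E}([v+v']-1).$$

The following rules eliminate a wire $z$ and preserve rank. Here $f$ and $b$ do not involve $z$, and $a$ is another wire:
$$[f]\rightsquigarrow2[f],\qquad [z\,g(z)]\rightsquigarrow[g(0)],$$
$$[(z+a)g(z)]\rightsquigarrow[g(a)],\qquad [(z+b)f]\rightsquigarrow[f]+[b^2f].$$
The third rule is Lemma 2.1. The fourth follows by row reduction of $\left(\begin{smallmatrix}b&0\\1&b\end{smallmatrix}\right)$.

For a pendant path $v-y-z$, eliminating $z$ turns $(1-[z])([y+z]-1)$ into $-[y]$. Eliminating $y$ then leaves $1-[v]$. So the two pendant paths change the vertex factor at $v$ to
$$(1-[v])^3=1-[v^3].$$
For a wire, this factor may be replaced by $1$.

For a wire $a$, put
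$$\sigma_j(a,b)=[a+b]-[b^2]-j(1-[a])(1-[b]).$$
Eliminating the middle vertex of $a-y-b$ gives
$$(1-[y])([a+y]-1)([y+b]-1)\rightsquigarrow\sigma_1(a,b).$$
Eliminating a wire $z$ gives $(1-[z])\sigma_1(z,b)\rightsquigarrow1-[b]$, and hence
$$\sigma_j(a,z)\sigma_1(z,b)\rightsquigarrow\sigma_{j+1}(a,b).$$
Thus a path of twelve edges contributes $\sigma_6(a,b)=[a+b]-[b^2]$.

Between two wires this is $[a+b]$, as required. Three parallel paths from a wire $a$ to a former hub $u$ contribute
$$([a+u]-[u^2])^3=[u^2(u+3a)]-[u^6].$$
Since $u^{2k+3}=0$, every term using $[u^6]$ or the vertex term $[u^3]$ vanishes. The surviving factor at $u$ is $u^{2k}\prod_a(u+3a)$. The power $u^{2k}$ restores $d_u=3$, and rescaling $u$ by $3$ recovers the factor in $e_G$ up to a unit. ∎

## 6. Proof of Theorem A

Proposition 4.2, Lemma 5.1 and Theorem 3.2(1) decide $\mathcal L$ from four values ${}^ph_{x,w}(1)$. This proves the last assertion of Theorem A.

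Apply either lemma of §5 to the networks of Proposition 4.2. The resulting words $\eta,\zeta$ have all letters, and all partial sums of $\zeta-\eta$, bounded by a positive integer $c_0$ independent of $p$ and $\omega$. From now on let $p>4c_0$.

### Decomposition numbers

We use the identities [Do, Er]
$$(T(\mu):\nabla(\lambda))=[\nabla(\lambda'):L(\mu')]=[S^\lambda:D^\mu]. \tag{6.1}$$
Primes denote conjugate partitions, the general linear groups have rank at least the relevant numbers of parts, and the last equality requires $\mu$ to be $p$-regular. Also, the multiplicity of $T(\lambda)$ in $\bigotimes_i\Lambda^{\alpha_i}V$, with $V$ the natural module, is $\dim L(\lambda')_\alpha$ [Do].

We need one standard geometric identity. If $W_I$ is a finite standard parabolic subgroup and $t$ is minimal in $tW_I$, then
$$ {}^ph_{tu,tv}={}^ph_{u,v}\qquad(u,v\in W_I). \tag{6.2}$$
Indeed, the Schubert variety of $tv$ has an open union of cells isomorphic to $\mathbb A^{\ell(t)}$ times the Schubert variety of $v$.

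Put $\rho=(N-1,\dots,0)$. Let $\gamma\in\mathbb Z_{\ge0}^N$ satisfy $\gamma_i-\gamma_{i+1}\ge2$ and $N\mid\sum\gamma_i$. For words $\theta$ of a fixed content with letters in $\{1,\dots,p\}$, set
$$\lambda_\theta=p\gamma+\theta-\rho .$$
This is a partition with distinct parts. We claim that
$$(T(\lambda_{\theta'}):\nabla(\lambda_\theta))=h_p(\theta,\theta'). \tag{6.3}$$

The tilting character formula of [RW] holds for all $p$ and all blocks. For $\lambda_0$ in the closed fundamental alcove, it reads
$$(T(w\cdot\lambda_0):\nabla(y\cdot\lambda_0))=\sum_{z\in S_N}(-1)^{\ell(z)}\,{}^ph_{zy,w}(1).$$
Here $y,w$ are minimal in their cosets $S_Ny,S_Nw$, and maximal modulo the stabilizer of $\lambda_0$.

Take $\lambda_0+\rho$ to be the decreasing rearrangement of $\theta$, and let $t=t_\gamma w_0$, where $t_\gamma$ is translation by $\gamma$. Our two weights correspond to $y=tu$ and $w=tv$. Here $u,v$ are the conjugates by $w_0$ of the maximal representatives of $\theta,\theta'$.

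All alcoves around $p\gamma$ are dominant, so $\ell(ztu')=\ell(z)+\ell(t)+\ell(u')$ for all $z,u'\in S_N$. Comparing minimal coset representatives shows that $ztu\le tv$ forces $z=1$. Now (6.2) and the diagram symmetry give (6.3).

Taking $\gamma=2\rho$ and using (6.1) proves hardness in part (2).

### Weight multiplicities

By Proposition 4.2 and Lemma 5.2, it suffices to compute $h_p^{-1}(\eta,\zeta)$ from polynomially many weight multiplicities.

Pad both words by inserting $c_0$ copies of the letter $3c_0$ between every two consecutive letters. By (6.2), this changes neither their Bruhat interval nor $h_p^{-1}(\eta,\zeta)$. Keep the names $\eta,\zeta,N$ for the padded words and their length.

Let $\Theta$ be the set of integer vectors $\theta$ between $\eta$ and $\zeta$ in dominance order that have the same multiset of residues modulo $p$ as $\eta$. Such a vector satisfies $|\theta_i-\eta_i|\le c_0$. Since $p>4c_0$, it is a rearrangement of $\eta$ with all padding letters in place. Moreover, $\Theta$ is convex in the Bruhat order.

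Put $\mu=2p\rho+\zeta-\rho$. For an integer $s\ge0$, take
$$t=1+pNs,\qquad \gamma=2\rho+Ns\mu,$$
so that $\lambda_\zeta=t\mu$. Let $M_t$ be the tensor product of the exterior powers given by the columns of $t\mu$. The linkage principle and (6.3) give
$$F(t):=\dim L(\lambda_\eta')_{(t\mu)'}=\sum_{\theta\in\Theta}h_p^{-1}(\eta,\theta)\,(M_t:\nabla(\lambda_\theta)).$$

We have $\operatorname{ch}M_t=x^{t\mu}(1+g)^t$, where $g$ is independent of $t$ and involves only weights below zero. By Weyl's formula, $(M_t:\nabla(\lambda_\theta))$ is the coefficient of $x^{\theta-\zeta}$ in
$$(1+g)^t\sum_{w\in S_N}\operatorname{sgn}(w)\,x^{w\rho-\rho}.$$
Hence $F$ is a polynomial in $t$ of degree at most $c_0N$. The queries $s=0,\dots,c_0N$ have polynomial size and determine it by interpolation.

Now evaluate at $t=0$. Suppose $w\rho-\rho=\theta-\zeta$. Then $w$ fixes every padding position and moves every other position by less than $c_0$. The other positions are more than $c_0$ apart, so $w=1$. Therefore
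$$F(0)=h_p^{-1}(\eta,\zeta).$$

Finally, the intervals between the $i$-th parts of $\lambda_\eta$ and $\lambda_\zeta$ are pairwise disjoint. So each partial sum of $\lambda_\eta'-\lambda_\zeta'$ lies between two consecutive partial sums of $\zeta-\eta$, and is at most $c_0$. This proves hardness in part (1).

### Membership in PSPACE

By [F1, §5], $\dim L(\lambda)_\mu$ is the rank modulo $p$ of a matrix indexed by the sequences of simple roots with sum $\lambda-\mu$. Its entries have polynomially many digits and are given by a recursion of polynomial depth. They are therefore computable in polynomial space.

Matrix rank over $\mathbb F_p$ can be computed in space polylogarithmic in the size of the matrix [Mu]. Recomputing entries on demand gives $\dim L(\lambda)_\mu$ in polynomial space.

The decomposition matrix is the Kostka matrix times the inverse of the unitriangular matrix $(\dim L(\lambda)_\mu)$. That inverse is an alternating sum over chains in dominance order. These chains have polynomial length, so the sum can be evaluated in polynomial space. Together with (6.1), this completes the proof. ∎

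## 7. Proof of Theorem C

### Part (1)

Let $p$ be an odd prime dividing the numerator of $\tau$, and work over $R=\mathbb Z_{(p)}$.

Carry along the reciprocal of each intermediate result in a computation of $\tau$. The reciprocal of $a+b$ is half the harmonic mean of $1/a$ and $1/b$. So $\tau$ occurs in a sequence $t_0=1,t_1,t_2,\dots$ of length $O(\kappa(\tau))$, in which each $t_k$ has one of the forms
$$t_i+t_j,\qquad t_i/2,\qquad \frac{2t_it_j}{t_i+t_j}\qquad(i,j<k).$$
Insert $t_i+t_j$ before each harmonic mean. Stop at the first term $t_n$ that is not a unit of $R$. This term must be a sum, so $0\ne t_n\in pR$.

We prove the following statement by downward induction on $k$.

> There is a simple network $G$ with wires $x_0,\dots,x_k$, and a graded $R[x_0,\dots,x_k]$-direct summand $K$ of $M_G$, such that $K$ is concentrated in two consecutive degrees and $K/\ell K$ has nonzero torsion, where $\ell=\sum_{i\le k}t_ix_i$.

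For $k=n$, leave $x_n$ isolated, and join each other $x_i$ to a new wire by a double edge. Then $M_G\cong R[x_n]/(x_n^2)$, and the other $x_i$ act as zero. Take $K=M_G$.

In the induction step, quadratic operators preserving $K$ vanish on it. So Lemma 2.1 applies to $K$: sum gates leave it unchanged and compute sums on it.

*Sum.* If $t_k=t_i+t_j$, replace $x_i$ by $x_i+x_k$, and then $x_j$ by $x_j+x_k$. Drop $x_k$ from the list. The operator $\ell$ is unchanged.

*Half.* If $t_k=t_i/2$, add a wire $z$, and a hub joined twice to $z$ and once to $x_k$. By Lemma 2.1, $K$ becomes $(2z+x_k)K[z]/(z^2)\cong K$, with $2z=x_k$. Replace $x_i$ by $x_i+z$ and drop $x_k$.

*Harmonic mean.* Let $Q$ be the algebra of a hub joined to three wires $\xi,\alpha,\beta$. It has top degree two, and
$$\int\xi\alpha=\int\xi\beta=\int\alpha\beta=1 .$$
Put
$$\gamma=t_i\alpha+t_j\beta-\tfrac12t_k\xi .$$
Then $\int\gamma^2=2t_it_j-t_k(t_i+t_j)=0$, and $\int\gamma\xi=t_i+t_j$ is a unit. Consequently
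$$Q=R[\xi,\gamma]/(\xi^2,\gamma^2)\ \oplus\ Z,$$
where $Z$ is the orthogonal complement of $\xi,\gamma$ in degree one. It is killed by $\xi$ and $\gamma$.

Take two copies $Q,Q'$, and join $x_k$ to both $\xi$ and $\xi'$. The summand $K$ becomes
$$\widetilde K=(x_k+\xi)(x_k+\xi')(K\otimes Q\otimes Q').$$
Let $K^-$ be the $(-1)$-eigenspace of the involution exchanging the two copies. Suppose $K$ lies in degrees $d,d+1$. The decompositions of $Q$ and $Q'$ split $\widetilde K$ as follows.

- The two free summands give $K[\gamma,\gamma']/(\gamma^2,\gamma'^2)$, shifted by two. Its antisymmetric part is $(\gamma-\gamma')K$, in degrees $d+3,d+4$.
- The mixed terms are $x_kK\otimes Z\otimes\xi'R[\gamma']/(\gamma'^2)$ and its mirror image. They also lie in degrees $d+3,d+4$.
- The term involving $Z\otimes Z'$ vanishes, because $x_k^2=0$.

Thus $K^-$ lies in two consecutive degrees. Attach sum gates to $\alpha,\alpha'$ and to $\beta,\beta'$. Their factors commute with the involution, so they respect the eigenspace decomposition. On $K^-$ they compute $\alpha+\alpha'$ and $\beta+\beta'$. Add these outputs to $x_i$ and $x_j$, respectively, and drop $x_k$.

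Since $\xi=\xi'=x_k$ on $\widetilde K$, the new operator is
$$\sum_{l<k}t_lx_l+t_i(\alpha+\alpha')+t_j(\beta+\beta')=\ell+\gamma+\gamma'.$$
It respects the displayed splitting and acts as $\ell$ on $(\gamma-\gamma')K\cong K$. So its cokernel on $K^-$ has torsion. This completes the induction.

Each step adds boundedly many vertices and edges. At $k=0$ we have a network of size $O(\kappa(\tau))$ whose module $M$ has torsion in $M/x_0M$.

Attach a copy of $x_0$, and then join it to $x_0$ a second time. For the resulting network $G'$, we have $M_{G'}=2x_0M\subset M\subset A_{G'}$. Thus $A_{G'}/M_{G'}$ has torsion, and $r_p(G')<r_0(G')$. Subdivide each edge into four and apply Theorem 3.2(3). A torsion prime for $S_N$ remains one for larger symmetric groups, so (1) follows.

### Part (2)

Let $p$ be large and put $L=\log p$. We find $q$ with $1\le q<p$ and $\kappa(p/q)=O(L/\log L)$.

First we use a counting argument going back to Korobov. Suppose a partial quotient of $p/q$ exceeds $10L$. The corresponding convergent of $q/p$ has a denominator $s<p$ such that
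$$sq\equiv r\pmod p,\qquad 0<|r|\le\frac p{10Ls}.$$
The number of such $q$ is at most $\sum_{s<p}p/(5Ls)<p-1$. So we may choose $p/q=[a_1;a_2,\dots,a_k]$ with all $a_i\le10L$.

Put $H=\lceil L^{1/3}\rceil$. In $O(H^2)$ operations, tabulate all fractions $a/b$ with $1\le a,b\le H$, by Euclid's algorithm. Also tabulate the integers $jH^i$ with $j\le H$ and $i\le3$. Each $a_i$ is a sum of at most four table entries. Thus each map $z\mapsto a_i+1/z$ costs $O(1)$ operations.

Cut $a_1,\dots,a_{k-1}$ into blocks, ending a block as soon as its continuant exceeds $H$. Continuants are supermultiplicative, so there are at most $1+L/\log H$ blocks.

Removing at most two final terms from a block leaves a block of even length with continuant at most $H$. If it is nonempty, its Möbius transformation has coefficients $1\le a,b,c,d\le H$ with $ad-bc=1$. The identity
$$\frac{az+b}{cz+d}=\frac{a-1}c+\cfrac1{c+\cfrac1{z+(d-1)/c}}$$
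evaluates it in $O(1)$ operations from the table, omitting any zero summand. Hence
$$\kappa(p/q)=O(H^2+L/\log H)=O(L/\log L).$$

By (1), $p$ is a torsion prime for $S_N$ once $N\ge C'\log p/\log\log p$. For a small absolute $c>0$ and large $N$, this covers all large primes $p\le N^{cN}$. Polo's theorem covers the finitely many remaining primes.

### Part (3)

Put $\tau_k=(2^k+1)/(2^k-1)$, which is in lowest terms. Then $\tau_1=3$, and
$$\tau_{k+l}=\frac1{\tau_k+\tau_l}+\frac1{1/\tau_k+1/\tau_l}.$$
Using the binary expansion of $k$, both $\kappa(\tau_k)$ and $\kappa(1/\tau_k)$ are $O(\log k)$. Now apply (1). ∎
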